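\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Cm}{{\mathbb C}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Fix}{{\rm Fix}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\rad}{{\rm rad}}
\newcommand{\nil}{{\rm nil}}
\newcommand{\Mh}{\widehat M}
\let\Ga=\Gamma
\let\Lam=\Lambda
\let\ga=\gamma

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Anosov Diffeomorphisms, Lattices in Lie Groups and Applications to Locally Homogeneous Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
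\maketitle

\begin{abstract}
Let $M$ be a closed manifold whose fundamental group is virtually a lattice in a connected Lie group and whose universal cover has finite-dimensional rational homology. We show that if $M$ carries a transitive Anosov diffeomorphism, then its fundamental group is virtually nilpotent. In particular, a closed aspherical locally homogeneous manifold with a transitive Anosov diffeomorphism is homeomorphic to an infranilmanifold. We also prove that no closed manifold which fibres over a hyperbolic surface carries a transitive Anosov diffeomorphism. For transitive diffeomorphisms, this answers a question of Gogolev and Lafont about products of surfaces and settles the remaining case among Thurston geometric $4$-manifolds. In the theorem on lattices, transitivity is needed only when the semisimple part of the lattice is virtually a product of surface groups.
\end{abstract}

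\section{Introduction}

A diffeomorphism $f$ of a closed Riemannian manifold $M$ is called {\it Anosov} if there are a $Df$-invariant splitting $TM=E^s\oplus E^u$ and constants $C>0$ and $0<\theta<1$ such that $\|Df^n|_{E^s}\|\leq C\theta^n$ and $\|Df^{-n}|_{E^u}\|\leq C\theta^n$ for all $n\geq 0$. It is {\it transitive} if it has a dense orbit. The basic examples are the hyperbolic automorphisms of tori, nilmanifolds and infranilmanifolds. A well-known conjecture, which goes back to Anosov and Smale \cite{Sm67}, asserts that a manifold carrying an Anosov diffeomorphism is homeomorphic to an infranilmanifold. It is also conjectured that every Anosov diffeomorphism is transitive. Both statements hold when $E^s$ or $E^u$ is one-dimensional, by Franks \cite{Fr70} and Newhouse \cite{Ne70}. Anosov diffeomorphisms of infranilmanifolds were classified by Franks \cite{Fr70} and Manning \cite{Ma74}.

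Infranilmanifolds are aspherical and locally homogeneous, so the other manifolds with these two properties are a natural test for the conjecture. Several families have been excluded. Hirsch \cite{Hi71} found obstructions for polycyclic fundamental groups. Yano \cite{Ya83} showed that negatively curved manifolds carry no transitive Anosov diffeomorphism. Gogolev and Lafont \cite{GL16} excluded all Anosov diffeomorphisms on products of an infranilmanifold with certain aspherical manifolds whose fundamental group has finite outer automorphism group, such as negatively curved manifolds of dimension at least three. For other obstructions see Ruelle and Sullivan \cite{RS75} and Gogolev and Rodriguez Hertz \cite{GR14}.

Surface groups have infinite outer automorphism groups, and Gogolev and Lafont asked whether a product of two closed aspherical surfaces, at least one of them hyperbolic, can carry an Anosov diffeomorphism. Neofytidis \cite{Ne21} proved that a Thurston geometric $4$-manifold with a transitive Anosov diffeomorphism is finitely covered by a product of two aspherical surfaces, which left exactly this case. Zhang \cite{Zh22} excluded those transitive Anosov diffeomorphisms of a product of two hyperbolic surfaces which have global product structure and are homotopic to a product of pseudo-Anosov maps. To our knowledge, the question has remained open even for transitive diffeomorphisms.

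In this paper we prove the conjecture for transitive diffeomorphisms of all closed aspherical locally homogeneous manifolds, in every dimension (Corollary~\ref{homog}). More generally, suppose that $\pi_1(M)$ is virtually a lattice in a connected Lie group and that the universal cover of $M$ has finite-dimensional rational homology. We show that $M$ carries no transitive Anosov diffeomorphism unless $\pi_1(M)$ is virtually nilpotent (Theorem~\ref{main}). We also show that there is no transitive Anosov diffeomorphism on $S\times X$, where $S$ is a closed hyperbolic surface and $X$ is an arbitrary closed manifold, nor on any other bundle over $S$ (Corollary~\ref{bundle}).

Transitivity is used only for quotients of $\pi_1(M)$ which are surface groups. For lattices whose semisimple part is not virtually a product of surface groups, Theorem~\ref{main} holds for all Anosov diffeomorphisms. We do not decide whether a product of surfaces can carry a non-transitive Anosov diffeomorphism.

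The proof uses a decomposition of lattices from the work of Palit, Prajapati and Shah \cite{PPS}, who showed that no automorphism of an infinite lattice $\Ga$ acts expansively on the space of its cyclic subgroups. They cut $\Ga$ along its largest solvable normal subgroup, which every automorphism preserves, into a polycyclic group and a virtually semisimple lattice, and they test the automorphism on the cyclic subgroups of these pieces. We use their decomposition to produce an invariant quotient $\Lam$, and we test $f$ on the cyclic subgroups of $\Lam\rtimes\Z$ generated by its closed orbits. Since the fixed point indices of $f$ do not cancel, every such subgroup must also come from a closed orbit of a model map on the classifying space of $\Lam$.

The hardest case is that of a pseudo-Anosov model. There the global shadowing argument of Handel \cite{Ha85} (see also Fathi \cite{Fa90}) gives a semiconjugacy from $f$ to the model. The main new point is that the local product structure of $f$ allows this semiconjugacy to be pushed off a singular point of the surface (Lemma~\ref{puncture}). The homomorphism onto the surface group then factors through a free group, which our finiteness hypothesis forbids.

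Section 2 contains the facts about closed orbits that we need. Section 3 is group-theoretic and constructs the invariant quotients. Quotients on which $f$ induces an outer automorphism of finite order are treated in Section 4, and surface group quotients in Section 5. The results on lattices are deduced in Section 6.

Throughout, $M$ is a closed connected smooth manifold of positive dimension. Covering spaces are connected and carry the lifted metric, and $\widetilde X$ is the universal cover of $X$. A {\it surface group} is the fundamental group of a closed orientable surface of genus at least two. A group is of {\it type F} if it has a finite classifying complex. For a lattice $\Ga$ in a connected Lie group, $\Ga_\rad$ and $\Ga_\nil$ are its largest solvable and largest nilpotent normal subgroups. Topological entropy is denoted by $h(f)$.

\section{Preliminaries}

Let $f$ be an Anosov diffeomorphism of $M$ and let $u=\dim E^u$. By structural stability we may, and do, assume that $f$ is of class $C^\infty$. The following facts are standard (see \cite{KH95}).
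\begin{enumerate}
\item[(I)] If $x$ and $x'$ are close enough, the local stable manifold of $x$ meets the local unstable manifold of $x'$ in a point $[x,x']$. Its distance from $x$ tends to $0$ uniformly with $d(x,x')$.
\item[(II)] For every $\epsilon>0$ there is $\delta>0$ such that every $\delta$-pseudo-orbit of period $n$ is $\epsilon$-shadowed by the orbit of a fixed point of $f^n$.
\item[(III)] $\limsup_n\frac1n\log\#\Fix(f^n)=h(f)$.
\item[(IV)] $f$ is transitive if and only if its periodic points are dense. In that case the points whose $\alpha$-limit set and $\omega$-limit set are both equal to $M$ are dense. We call such points {\it generic}.
\end{enumerate}

A finitely generated group has finitely many subgroups of each finite index. Hence, given a finite cover of $M$, some power of $f$ lifts to it. By (IV), powers and lifts of a transitive $f$ are transitive. We call $f$ {\it oriented} if $M$ and $E^u$ are oriented and $f$ preserves both orientations. This can always be arranged by passing to a finite cover and a power. If $f$ is oriented, every fixed point of $f^n$, $n\geq1$, has index ${\rm sign}\det(I-Df^n)=(-1)^u$.

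Let $N$ be a normal subgroup of $\pi_1(M)$ with $f_*N=N$. We call $\Lam=\pi_1(M)/N$ an {\it invariant quotient}. Let $\Mh\to M$ be the corresponding cover, with deck group $\Lam$. Let $\Pi$ be the group of all diffeomorphisms of $\Mh$ which cover a power of $f$. An element covering $f^n$ is said to have {\it degree} $n$. If $F$ has degree one, then $\Pi=\Lam\rtimes\langle F\rangle$. A point of $\Mh$ lies over a periodic point of $f$ exactly when it is fixed by an element of positive degree.

We call a cover of $M$ {\it homologically finite} if each of its finite covers, itself included, has finite-dimensional rational homology. When $M$ is replaced by a finite cover $M'$ and $N$ by $N\cap\pi_1(M')$, this property is retained and $\Lam$ is replaced by a subgroup of finite index.

Suppose that $\Lam$ has a finite classifying complex $B$. A {\it model} for $f$ is a homeomorphism $\phi$ of $B$ which induces the same outer automorphism of $\Lam$ as $f$. Some lift of $\phi$ induces the same automorphism as $F$. Letting $F$ act by this lift, we get an action of $\Pi$ on $\widetilde B$ which extends that of $\Lam$.

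To compare the two actions of $\Pi$ we use the Reidemeister trace (see \cite{Ge02}). Let $\psi\in\Aut(\Lam)$ and put $O=\{\psi(\beta)\beta^{-1}\mid\beta\in\Lam\}$. Let $C$ be a bounded complex of finitely generated free $\Q\Lam$-modules. A {\it $\psi$-map} of $C$ is a $\Q$-linear chain map $T$ with $T(\ga c)=\psi(\ga)T(c)$. Choose a homogeneous basis and set
$$\tau(C,T)=\sum_{e}(-1)^{\deg e}\sum_{\ga\in O}\big(\mbox{coefficient of $\ga e$ in $Te$}\big),$$
where $e$ runs over the basis. This number depends only on the chain homotopy class of $T$, and not on the basis. Now let $a$ be a lift of a self-map of a finite complex to a regular cover with deck group $\Lam$, with $a\ga=\psi(\ga)a$ for $\ga\in\Lam$. The theorem of Reidemeister and Wecken says that the value of $\tau$ for the map induced by $a$ on cellular chains is the fixed point index of the image of $\Fix(a)$ in the base.

The next lemma is a form of the product formula for fibrations, in the spirit of Bass \cite{Ba76}. We write $L(T)=\sum_q(-1)^q\tr(T|H_q(C))$ when $H_*(C)$ is finite-dimensional.

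\begin{lemma}\label{product}
Let $P=C_*(\widetilde B;\Q)$, and let $T_0$ be a $\psi$-map of $P$ inducing the identity on $H_0(P)=\Q$. If $C$ and $T$ are as above and $H_*(C)$ is finite-dimensional over $\Q$, then $\tau(C,T)=\tau(P,T_0)\,L(T)$.
\end{lemma}

\begin{proof}
We use induction on the number of nonzero homology groups. If there are none, $C$ is contractible and both sides vanish. Otherwise let $H=H_q(C)$ be the lowest nonzero one. With the diagonal action, $P\otimes_\Q H$ is a finite free resolution of $H$. A basis is given by the elements $e\otimes v$, where $e$ and $v$ run over bases of $P$ and $H$. Let $P'$ be this resolution shifted up by $q$, with the $\psi$-map $T'=T_0\otimes T$. We have $\ga e\otimes Tv=\ga(e\otimes\ga^{-1}Tv)$. For $\ga=\psi(\beta)\beta^{-1}$, the operator $\ga^{-1}T$ on $H$ equals $\beta T\beta^{-1}$. Hence
$$\tau(P',T')=(-1)^q\,\tr(T|H)\,\tau(P,T_0).$$

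As $C$ has no homology below degree $q$, homotopy classes of chain maps from $C$ to a resolution starting in degree $q$ correspond bijectively to the maps they induce on $H_q$. So there is a chain map $g:C\to P'$ inducing the identity on $H$, and $gT$ is homotopic to $T'g$. A homotopy between them defines a triangular $\psi$-map $T''$ of the mapping cone $C''$ of $g$, with diagonal blocks $T'$ and $T$. Thus $\tau(C'',T'')=\tau(P',T')-\tau(C,T)$. The homology of $C''$ consists of the groups $H_i(C)$ with $i>q$, shifted up by one, and $T''$ acts on them as $T$. The induction hypothesis for $C''$ completes the proof.
\end{proof}

\begin{lemma}\label{transfer}
Let $f$ be oriented, let $\Mh$ be homologically finite, and fix a model for $f$ on $B$. If $a\in\Pi$ has positive degree and fixes a point of $\Mh$, then it fixes a point of $\widetilde B$.
\end{lemma}

\begin{proof}
Let $m(a)$ be the number of points in the image of $\Fix(a)$ in $M$. Apply Lemma~\ref{product} to $C=C_*(\Mh;\Q)$, with $\psi(\ga)=a\ga a^{-1}$. Since all indices equal $(-1)^u$, we get
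\begin{equation}\label{count}
(-1)^u\,m(a)=\tau(P,a)\,L(a).
\end{equation}
If $a$ has no fixed point in $\widetilde B$, then $\tau(P,a)=0$, and so $m(a)=0$.
\end{proof}

A {\it $\delta$-chain} from $x$ to $y$ in $\Mh$ consists of points $x=x_0,\dots,x_n=y$, $n\geq1$, and elements $a_1,\dots,a_n\in\Pi$ of degree one such that $d(a_ix_{i-1},x_i)<\delta$ for all $i$. Its {\it label} is $a_n\cdots a_1$. The following lemma is a version of the fact that the closed orbits of a transitive Anosov flow generate the fundamental group (cf.\ Adachi \cite{Ad87}).

\begin{lemma}\label{chain}
There is $\delta>0$ for which the following hold:
\begin{enumerate}
\item[$(1)$] The label of any $\delta$-chain from a point to itself has a fixed point in $\Mh$.
\item[$(2)$] If $f$ is transitive and $o\in\Mh$, then the labels of the $\delta$-chains from $o$ to $o$ form a semigroup $\Sigma$ which generates the group $\Pi$.
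\end{enumerate}
\end{lemma}

\begin{proof}
$(1)$: Let $\ell$ be a Lipschitz constant for $f$. Choose $\epsilon>0$ so that distinct points of a $\Lam$-orbit are more than $(\ell+2)\epsilon$ apart, and take $\delta<\epsilon$ as in (II). A chain with $x_n=x_0$ projects to a periodic $\delta$-pseudo-orbit. Lift the points of a shadowing periodic orbit to points $z_i$ within $\epsilon$ of $x_i$, with $z_n=z_0$. Then $a_iz_{i-1}$ and $z_i$ lie in one $\Lam$-orbit and are at most $(\ell+2)\epsilon$ apart, so they are equal. Hence the label fixes $z_0$.

$(2)$: Chains can be concatenated, so $\Sigma$ is a semigroup. Let $H$ be the group it generates. By transitivity, any two points of $M$ are joined by a $\delta$-pseudo-orbit. Hence any two points of $\Mh$ are joined by a $\delta$-chain. If $s$ labels a chain from $o$ to $x$ and $r$ labels one from $x$ to $o$, then $rs\in\Sigma$. So the labels of all chains from $o$ to $x$ lie in a single coset $c(x)\in\Pi/H$.

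The end point of a chain can be moved slightly without changing the label. Therefore $c$ is locally constant, and $c(x)=c(o)=H$ for all $x$. If $a$ has degree one, appending the step $a$ to a chain from $o$ to $o$ shows that $c(ao)=aH$. Thus $H$ contains every element of degree one, and $H=\Pi$.
\end{proof}

\section{Invariant quotients of lattices in connected Lie groups}

In this section we find, for a lattice which is not virtually nilpotent, a quotient whose automorphisms are well understood. The starting point is the following structure theorem.

\begin{theorem}[Palit, Prajapati and Shah; {\cite[Propositions 3.2 and 3.3]{PPS}}]\label{pps}
Let $\Ga$ be a lattice in a connected Lie group. Then $\Ga_\rad$ is polycyclic. If $\Ga/\Ga_\rad$ is infinite, it has a normal subgroup of finite index which is a lattice in a connected semisimple Lie group with finite centre and no compact factors.
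\end{theorem}

We say that $\Ga$ is of {\it surface type} if $\Ga/\Ga_\rad$ has a subgroup of finite index which is a direct product of one or more surface groups.

\begin{proposition}\label{quotient}
Let $\Ga$ be a lattice in a connected Lie group and let $T\in\Aut(\Ga)$. Suppose that $\Ga$ is not virtually nilpotent. Then there exist $n\geq 1$, a subgroup $\Ga'$ of finite index in $\Ga$ and a normal subgroup $N$ of $\Ga'$, both invariant under $T^n$, such that the following hold:
\begin{enumerate}
\item[$(a)$] If $N'$ has finite index in $N$ and $V$ is a finite-dimensional $\Q N'$-module, then $H_*(N';V)$ is finite-dimensional.
\item[$(b)$] The group $\Lam=\Ga'/N$ is nontrivial and of type F.
\item[$(c)$] Either $T^n$ induces an inner automorphism of $\Lam$, or $\Lam$ is free of rank at least two, or $\Lam$ is a surface group and $\Ga$ is of surface type.
\end{enumerate}
\end{proposition}

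\begin{proof}
In both cases below, $N$ has a polycyclic normal subgroup with quotient of type F. This property passes to subgroups of finite index, and polycyclic groups are virtually of type F. So $(a)$ will follow from the Hochschild--Serre spectral sequence.

\smallskip
\noindent{\bf Case 1:} $\Ga/\Ga_\rad$ is finite. Then $\Ga$ is virtually polycyclic. By Mal'cev's theorem it has a torsion-free polycyclic subgroup $\Ga'$ of finite index such that $\Lam=\Ga'/\Ga'_\nil$ is free abelian (cf.\ \cite{Ra72}, Chapter IV). Put $N=\Ga'_\nil$. The group $\Lam$ is nontrivial by hypothesis. Replacing $T$ by a power, we may assume that it preserves $\Ga'$, and hence $N$.

The group $\Lam$ acts on the factors of the upper central series of $N$, which are free abelian. The weights of these actions form a finite set of homomorphisms $\Lam\to\Cm^*$, which $T$ permutes. The preimage in $\Ga'$ of their common kernel acts unipotently on all these factors and is abelian modulo $N$. It is therefore a nilpotent normal subgroup, and equals $N$. So the weights separate the elements of $\Lam$, and a power of $T$ which fixes each weight is trivial on $\Lam$.

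\smallskip
\noindent{\bf Case 2:} $\Ga/\Ga_\rad$ is infinite. This group has no nontrivial solvable normal subgroup. Hence the lattice given by Theorem~\ref{pps} has trivial centre and embeds as a lattice in the adjoint group. By Selberg's lemma and Theorem 5.22 of \cite{Ra72}, it has a subgroup of finite index of the form $\Lam_1\times\dots\times\Lam_r$. Here each $\Lam_i$ is a torsion-free irreducible lattice in a nontrivial connected semisimple group $G_i$ with trivial centre and no compact factors. Each $\Lam_i$ is of type F (cf.\ \cite{BGS}, \S13). Let $\Ga'$ be the preimage of this product in $\Ga$. We may assume that $T$ preserves $\Ga'$, so that it acts on the product.

By the Borel density theorem, $\Lam_i$ has trivial centre. It is also directly indecomposable, since the Zariski closures of two direct factors would split $G_i$, contrary to irreducibility. Each $\Lam_i$ is the centraliser of the other factors, and a centraliser splits along every direct decomposition. So each $\Lam_i$ lies in one factor of any such decomposition. It follows that $T$ permutes the $\Lam_i$, and we may assume that it preserves each of them.

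If $G_i\not\cong{\rm PSL}(2,\R)$, then $\Lam_i$ has finite outer automorphism group, by the strong rigidity theorems of Mostow, Prasad and Margulis \cite{Mo73,Pr73,Ma91}. If $G_i\cong{\rm PSL}(2,\R)$, then $\Lam_i$ is a surface group or is free of rank at least two. Choose $i$ such that $\Lam_i$ is not a surface group, if this is possible, and let $i=1$ otherwise. The kernel $N$ of $\Ga'\to\Lam_i$ has the required properties.
\end{proof}

For fibre bundles, invariance of the quotient will come from the next lemma. Recall that a {\it limit group} is a finitely generated group in which every finite subset is mapped injectively by some homomorphism to a free group. Surface groups are limit groups \cite{Ba62}. By a theorem of Bridson and Howie \cite{BH07}, a nontrivial normal subgroup with finite first Betti number in a non-abelian limit group has finite index.

\begin{lemma}\label{kernels}
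Let $\Ga$ be a finitely generated group and let $\Lam$ be a surface group. Then only finitely many normal subgroups $N$ of $\Ga$ satisfy $\Ga/N\cong\Lam$ and $\dim H_1(N;\Q)<\infty$.
\end{lemma}

\begin{proof}
Embed $\Lam$ in ${\rm SL}(2,\Cm)$. For each such $N$ choose a surjection $\rho_N:\Ga\to\Lam$ with kernel $N$. The Zariski closure of the set of all $\rho_N$ in $\Hom(\Ga,{\rm SL}(2,\Cm))$ has finitely many irreducible components. Let $Y$ be one of them. The $\rho_N$ which lie in $Y$ are dense in it, and it is enough to show that there is only one.

Let $K$ be the common kernel of the members of $Y$. Given finitely many elements outside $K$, the members of $Y$ which kill one of them form a proper closed subset. So some $\rho_N\in Y$ kills none of them. Since $\Lam$ is a non-abelian limit group, so is $\Ga/K$. For $\rho_N\in Y$, the normal subgroup $N/K$ has infinite index and finite first Betti number. Hence $N=K$.
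\end{proof}

\section{Anosov diffeomorphisms and outer automorphisms of finite order}

Here we show that an Anosov diffeomorphism cannot act with finite order on an invariant quotient of the kind constructed above. Transitivity is not assumed. For a product of an infranilmanifold with a suitable aspherical manifold, this is the main theorem of \cite{GL16}, and the case $\Lam=\Z$ goes back to \cite{Hi71}. The proof uses the principle, familiar from \cite{RS75,SW75}, that homological growth at the rate $h(f)$ occurs only in degree $u$. We obtain it from Kozlovski's formula \cite{Ko98}: for a $C^\infty$ map $f$ of a closed manifold,
\begin{equation}\label{koz}
h(f)=\lim_{n\to\infty}\frac1n\log\int_M\max_k\|\wedge^kD_xf^n\|\,dx.
\end{equation}

\begin{theorem}\label{finite}
Let $f$ be an Anosov diffeomorphism of $M$. Let $\Lam$ be a nontrivial invariant quotient of type F such that $\Mh$ is homologically finite. Then the outer automorphism of $\Lam$ induced by $f$ has infinite order.
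\end{theorem}

\begin{proof}
Suppose that it has finite order. This persists in finite covers, because some power of any element of $\Lam$ lies in a given subgroup of finite index. So we may assume that $f$ is oriented and has a lift $F$ which commutes with $\Lam$. The identity map of $B$ is then a model, with $F$ acting trivially on $\widetilde B$.

\smallskip
\noindent{\bf Step 1:} As $\Lam$ acts freely on $\widetilde B$, Lemma~\ref{transfer} shows that an element $\ga F^n$, $n\geq1$, can fix a point of $\Mh$ only if $\ga=1$. Thus every fixed point of $f^n$ lifts to a fixed point of $F^n$, and (\ref{count}) becomes
$$(-1)^u\,\#\Fix(f^n)=\chi(B)\,L(F^n).$$
By (III), $F$ has an eigenvalue $\mu$ on $H_*(\Mh;\Cm)$ with $|\mu|\geq e^{h(f)}$.

\smallskip
\noindent{\bf Step 2:} We show that $d(F^nx,x)$ is bounded, uniformly in $x\in\Mh$ and $n\in\Z$. Let $\delta$ be as in Lemma~\ref{chain}, and partition $M$ into $m$ sets of diameter less than $\delta$. Suppose that $x$ and $F^jx$, $j\geq1$, lie over the same set. Then $d(\ga F^jx,x)<\delta$ for some $\ga\in\Lam$, so $\ga F^j$ labels a $\delta$-chain from $x$ to $x$. By Lemma~\ref{chain}\,(1) and Step 1, $\ga=1$. Thus $d(F^jx,x)<\delta$.

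The function $d(Fx,x)$ is $\Lam$-invariant, so it is bounded by some $C_0$. Given an orbit segment $x,\dots,F^nx$, jump to its last point lying over the same set as $x$, take one further step if possible, and repeat. No set is used twice. Hence $d(F^nx,x)\leq m(\delta+C_0)$ for $n\geq0$, and by symmetry for all $n$.

\smallskip
\noindent{\bf Step 3:} Of the singular values of $D_xf^n$, the largest $u$ are at least $C^{-1}\theta^{-n}$ and the others are at most $C\theta^n$. So $\|\wedge^kD_xf^n\|\leq C_1\theta^n\|\wedge^uD_xf^n\|$ for $k\ne u$, with $C_1$ independent of $x$ and $n$.

Let $\alpha$ and $\beta$ be smooth forms on $\Mh$ of degrees $k\neq u$ and $\dim M-k$, one of which has compact support. By Step 2, the form $(F^n)^*\alpha\wedge\beta$ is supported in a fixed compact set, and it involves only the values of $\alpha$ on a fixed compact set. By (\ref{koz}),
$$\limsup_{n\to\infty}\Big|\int_{\Mh}(F^n)^*\alpha\wedge\beta\,\Big|^{1/n}\leq\theta e^{h(f)}<|\mu|.$$
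The Poincar\'e pairing between $H^*(\Mh;\Cm)$ and $H^*_c(\Mh;\Cm)$ is nondegenerate. Therefore, for $k\neq u$, the number $\mu$ is not an eigenvalue of $F^*$ on $H^k(\Mh;\Cm)$ or on $H^k_c(\Mh;\Cm)$. In particular, the generalised $\mu$-eigenspace $V\ne0$ of $F$ on $H_*(\Mh;\Cm)$ lies in degree $u$. It is a direct summand as a $\Lam$-module.

\smallskip
\noindent{\bf Step 4:} The cohomology of $\Hom_{\Cm\Lam}(C_*(\Mh;\Cm),\Cm\Lam)$ is $H_c^*(\Mh;\Cm)$. So there is a universal coefficient spectral sequence
$$E_2^{p,q}=\Ext^p_{\Cm\Lam}\big(H_q(\Mh;\Cm),\Cm\Lam\big)\ \Longrightarrow\ H^{p+q}_c(\Mh;\Cm),$$
on which $F$ acts. All its terms are annihilated by a nonzero polynomial in $F$, so we may pass to generalised $\mu$-eigenspaces. Only the row $q=u$ remains. Hence the generalised $\mu$-eigenspace of $H_c^{p+u}(\Mh;\Cm)$ is
$$\Ext^p_{\Cm\Lam}(V,\Cm\Lam)\cong H^p(\Lam;V^*\otimes\Cm\Lam)\cong H^p(\Lam;\Cm\Lam)^{\dim V}.$$
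Take $p$ to be the cohomological dimension of $\Lam$ over $\Cm$. Since $\Lam$ is nontrivial and of type F, it is infinite, $p\geq1$ and $H^p(\Lam;\Cm\Lam)\ne0$ (cf.\ \cite{Br82}, Chapter VIII). So $\mu$ is an eigenvalue on $H_c^{p+u}(\Mh;\Cm)$, which contradicts Step 3.
\end{proof}

\section{Anosov diffeomorphisms and surface group quotients}

We turn to the case $\Lam=\pi_1(S)$, where $S$ is a closed orientable surface of genus at least two. By the theorems of Dehn--Nielsen and Thurston, some power of $f$ has a model $\phi:S\to S$ which either preserves an essential simple closed curve or is pseudo-Anosov. We use the following standard properties of a pseudo-Anosov model with dilatation $\lambda>1$ (see \cite{FLP,Ha85}).
\begin{enumerate}
\item[(P1)] The invariant foliations define a singular flat metric on $S$, whose lift $d$ to $\widetilde S$ is proper and CAT(0). Their transverse measures define pseudometrics $d_u$ and $d_s$ on $\widetilde S$, vanishing along stable and unstable leaves respectively, with $d\leq d_u+d_s\leq 2d$. An element of $\Pi$ of degree $n$ multiplies $d_u$ by $\lambda^n$ and $d_s$ by $\lambda^{-n}$.
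\item[(P2)] There is a singular point $p$, periodic under $\phi$, with $k\geq3$ stable and $k$ unstable prongs, which alternate around it. They cut a neighbourhood $W$ of $p$ into $2k$ Euclidean squares, called {\it quadrants}. In a lift of $W$, the number $d_u(y,y')$ is the distance between the projections of $y$ and $y'$, along stable leaves, to the union of the unstable prongs. The symmetric statement holds for $d_s$.
\end{enumerate}

The proof of the first lemma is Handel's global shadowing argument \cite{Ha85}. In general that argument gives a semiconjugacy only on a closed invariant subset. Lemma~\ref{transfer} is what makes this subset the whole manifold.

\begin{lemma}\label{semi}
Let $f$ be transitive and oriented, let $\Mh$ be homologically finite, and suppose that $f$ has a pseudo-Anosov model $\phi$. Then there is a continuous $\Pi$-equivariant map $\hat\xi:\Mh\to\widetilde S$.
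\end{lemma}

\begin{proof}
Put $D=d_u+d_s$. Since $\widetilde S$ is contractible, there is a continuous $\Lam$-equivariant map $g:\Mh\to\widetilde S$. Fix $F\in\Pi$ of degree one. The functions $D(g(F^{\pm1}x),F^{\pm1}g(x))$ are $\Lam$-invariant, so they are bounded by a constant $C_2$. Let $R=2C_2/(\lambda-1)$ and
$$Z=\{(x,y)\in\Mh\times\widetilde S\mid D(g(bx),by)\leq R\ \mbox{ for all }b\in\Pi\}.$$
This set is closed and $\Pi$-invariant, and its projection to $\Mh$ is proper. If $(x,y)$ and $(x,y')$ lie in $Z$, then $\lambda^nd_u(y,y')+\lambda^{-n}d_s(y,y')\leq2R$ for all $n\in\Z$. So $y=y'$, and the projection is injective.

Let $x\in\Mh$ be fixed by an element $a$ of positive degree. By Lemma~\ref{transfer}, $a$ fixes some $y\in\widetilde S$. The number $d_u(g(bx),by)$ depends only on the degree of $b$ modulo the degree of $a$. It therefore attains a maximum $\Delta$ at some $b$. Then
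$$\Delta\geq d_u(g(Fbx),Fby)\geq d_u(Fg(bx),Fby)-C_2=\lambda\Delta-C_2,$$
so $\Delta\leq R/2$. Using $F^{-1}$, we get the same bound for $d_s$. Thus $(x,y)\in Z$.

Such points $x$ are dense by (IV). The projection $Z\to\Mh$ is therefore a proper continuous bijection, hence a homeomorphism. So $Z$ is the graph of the required map.
\end{proof}

The map $\hat\xi$ descends to a map $\xi:M\to S$ with $\xi\circ f=\phi\circ\xi$, and $\xi_*$ is the quotient homomorphism $\pi_1(M)\to\Lam$. Brackets exist everywhere in $M$, but not near the singular point $p$. The next lemma draws the consequence.

\begin{lemma}\label{puncture}
Under the hypotheses of Lemma~\ref{semi}, the homomorphism $\xi_*$ factors through the free group $\pi_1(S\setminus\{p\})$.
\end{lemma}

\begin{proof}
\noindent{\bf Step 1:} If $x\in M$ is generic, then $\xi(x)$ is neither $p$ nor a point of a prong at $p$. Indeed, the $\alpha$-limit set and the $\omega$-limit set of $\xi(x)$ both equal $\xi(M)$. If $\xi(x)$ were such a point, one of these sets would be the finite orbit of $p$. As $M$ is connected, $\xi$ would be constant, whereas $\xi_*$ is surjective.

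\smallskip
\noindent{\bf Step 2:} Choose $\eta>0$ such that $W$ contains the ball of radius $10\eta$ about $p$ and all balls of radius $10\eta$ in $S$ lift isometrically to $\widetilde S$. The map $\hat\xi$ is uniformly continuous. By (I), there is $\delta_1>0$ with the following property. If $x,x'\in\Mh$ and $d(x,x')<\delta_1$, then $[x,x']$ and $[x',x]$ exist, and the images under $\hat\xi$ of these two points and of $x'$ are within $\eta$ of $\hat\xi(x)$.

Let $x,x'\in M$ be generic, with $d(x,x')<\delta_1$ and $d(\xi(x),p)\leq2\eta$. By Step 1, $\xi(x)$ and $\xi(x')$ lie in open quadrants. We claim that {\it these quadrants are equal or adjacent}.

Pass to nearby lifts in $\Mh$, denoted by the same letters, and let $z=[x,x']$. The forward orbits of $z$ and $x$ under a lift of $f$ stay close. So $\lambda^nd_u(\hat\xi z,\hat\xi x)$ is bounded for $n\geq0$, and $d_u(\hat\xi z,\hat\xi x)=0$. In the same way $d_s(\hat\xi z,\hat\xi x')=0$. Let $U$ and $T$ be the unstable and the stable prong bounding the quadrant of $\hat\xi x$, and define $U'$ and $T'$ likewise for $\hat\xi x'$. By (P2), $\hat\xi z$ lies in an open quadrant bounded by $U$ and $T'$. Applying the same argument to $[x',x]$, we find a quadrant bounded by $U'$ and $T$.

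Consider the graph whose vertices are the prongs and whose edges are the quadrants. It is a cycle of length $2k\geq6$. If $U\ne U'$ and $T\ne T'$, then $U,T,U',T'$ would be a cycle of length four in it. Hence $U=U'$ or $T=T'$, which proves the claim.

\smallskip
\noindent{\bf Step 3:} Take a triangulation of $M$ with simplices of diameter less than $\delta_1/3$. For each vertex $v$ choose a generic point $x_v$ within $\delta_1/3$ of $v$. Define $\xi'$ on the $1$-skeleton by $\xi'(v)=\xi(x_v)$, sending each edge to the shortest geodesic between the images of its ends.

Consider a $2$-simplex. The images $y_0,y_1,y_2$ of its vertices are within $\eta$ of each other. If $d(y_0,p)>\eta$, the image of its boundary lies in the closed ball of radius $\eta$ about $y_0$, which is convex and misses $p$. Otherwise all three points are within $2\eta$ of $p$. By Step 2 their quadrants are pairwise equal or adjacent, so all three points lie in two adjacent open quadrants. These quadrants, together with the open prong between them, form an open Euclidean rectangle which misses $p$. Straight segments in this rectangle are local geodesics, so it contains the shortest geodesics joining the $y_i$.

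In both cases the boundary of the simplex is mapped into a contractible subset of $S\setminus\{p\}$. Hence $\xi'$ extends to a map from the $2$-skeleton of $M$ to $S\setminus\{p\}$. On the $1$-skeleton, $\xi'$ is within $2\eta$ of $\xi$, so the two maps are homotopic there as maps into $S$. They therefore induce the same homomorphism $\pi_1(M)\to\pi_1(S)$, up to a change of base point.
\end{proof}

We can now prove the main result about surfaces. No invariance is assumed in its statement.

\begin{theorem}\label{surface}
Suppose that $M$ has a homologically finite regular cover whose deck group is a surface group. Then $M$ carries no transitive Anosov diffeomorphism.
\end{theorem}

\begin{proof}
Let $\Mh$ be the cover, $N=\pi_1(\Mh)$ and $\Lam=\pi_1(M)/N=\pi_1(S)$. Suppose that $f$ is a transitive Anosov diffeomorphism of $M$. By Lemma~\ref{kernels}, there are only finitely many subgroups among the $f_*^jN$, so a power of $f$ preserves $N$. Passing to a finite cover and a further power, we may assume that $\Lam$ is an invariant quotient, that $f$ is oriented, and that $f$ has a model $\phi$ which either preserves an essential simple closed curve or is pseudo-Anosov.

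Suppose that $\phi$ preserves such a curve $c$. Then $\Pi$ acts on the tree dual to the preimage of $c$ in $\widetilde S$, and $\Lam$ has no fixed point in this tree. Let $\Sigma$ be the semigroup of Lemma~\ref{chain}. By Lemmas~\ref{chain}\,(1) and~\ref{transfer}, each element of $\Sigma$ fixes a point of $\widetilde S$, and hence a point of the tree. Since $\Pi$ is finitely generated, it is generated by finitely many elements $a_i\in\Sigma$. All the $a_i$ and all the products $a_ia_j$ have fixed points in the tree. By Serre's lemma (\cite{Se80}, I.6.5), applied to the barycentric subdivision, $\Pi$ has a fixed point. This is a contradiction.

Suppose that $\phi$ is pseudo-Anosov. By Lemma~\ref{puncture}, the quotient homomorphism is a composite of surjections $\pi_1(M)\to E\to\Lam$, where $E$ is a finitely generated free group. The image of $N$ in $E$ is the kernel of $E\to\Lam$. It has infinite index, and it is nontrivial because $\Lam$ is not free. A nontrivial normal subgroup of infinite index in a free group is free of infinite rank. Hence $H_1(\Mh;\Q)=H_1(N;\Q)$ is infinite-dimensional, again a contradiction.
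\end{proof}

\begin{corollary}\label{bundle}
Suppose that $M$ is finitely covered by a fibre bundle over a closed hyperbolic surface $S$, with a closed manifold as fibre. Then $M$ carries no transitive Anosov diffeomorphism. In particular, this holds for $M=S\times X$, for every closed manifold $X$.
\end{corollary}

\begin{proof}
After passing to finite covers, we may assume that $M$ itself is such a bundle, with orientable base and connected fibre. The pull-back of the bundle to $\widetilde S$ is a regular cover of $M$ with deck group $\pi_1(S)$. It is homotopy equivalent to the fibre, and so it is homologically finite. Theorem~\ref{surface} applies.
\end{proof}

\section{Anosov diffeomorphisms and lattices in Lie groups}

The results of the last three sections combine to give our main theorem. Its hypotheses hold, for instance, for every compact quotient $G/\Ga$ of a connected Lie group by a discrete subgroup.

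\begin{theorem}\label{main}
Let $M$ be a closed manifold such that $H_*(\widetilde M;\Q)$ is finite-dimensional. Suppose that $\pi_1(M)$ has a subgroup $\Ga$ of finite index which is isomorphic to a lattice in a connected Lie group. Let $f$ be an Anosov diffeomorphism of $M$. If $f$ is transitive, or if $\Ga$ is not of surface type, then $\pi_1(M)$ is virtually nilpotent. If in addition $M$ is aspherical, then it is homeomorphic to an infranilmanifold.
\end{theorem}

\begin{proof}
For the first assertion we may pass to finite covers and powers, so assume that $\pi_1(M)=\Ga$. Suppose that $\Ga$ is not virtually nilpotent, and apply Proposition~\ref{quotient} to an automorphism induced by $f$. Replace $M$ by the cover corresponding to $\Ga'$ and $f$ by the corresponding lift of $f^n$. Then $\Lam=\Ga'/N$ is a nontrivial invariant quotient of type F.

For $N'$ of finite index in $N$, the homology of $\widetilde M/N'$ is computed by a spectral sequence with terms $H_p(N';H_q(\widetilde M;\Q))$. By Proposition~\ref{quotient}\,$(a)$, the cover $\Mh$ is therefore homologically finite. We rule out the three alternatives in Proposition~\ref{quotient}\,$(c)$.

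The first contradicts Theorem~\ref{finite}. In the second, $\Lam$ is free of rank at least two, and we may pass to a finite cover so that $M$ is orientable. Then $\Mh$ has infinitely many ends, so $H_{\dim M-1}(\Mh;\Q)\cong H^1_c(\Mh;\Q)$ is infinite-dimensional, which is impossible. In the third, $\Ga$ is of surface type, so $f$ is transitive by hypothesis. This contradicts Theorem~\ref{surface}. Hence $\pi_1(M)$ is virtually nilpotent.

A closed aspherical manifold with virtually nilpotent fundamental group is homeomorphic to an infranilmanifold. This is due to Farrell and Hsiang \cite{FH83} in dimensions at least five, and to Freedman and Quinn (\cite{FQ90}, \S11.5) in dimension four. In dimensions at most three, $E^s$ or $E^u$ is one-dimensional, and $M$ is a torus by \cite{Fr70,Ne70}.
\end{proof}

\begin{corollary}\label{homog}
Let $M$ be a closed locally homogeneous Riemannian manifold which carries a transitive Anosov diffeomorphism. Then $\pi_1(M)$ is virtually nilpotent. If $M$ is aspherical, then it is homeomorphic to an infranilmanifold.
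\end{corollary}

\begin{proof}
By Singer's theorem \cite{Si60}, the isometry group $G$ of $\widetilde M$ acts transitively. Its stabilisers are compact, so $G$ has finitely many connected components and $\pi_1(M)$ is a cocompact lattice in it. The intersection of $\pi_1(M)$ with the identity component of $G$ has finite index in $\pi_1(M)$ and is a lattice in that component. Moreover, $\widetilde M$ is homotopy equivalent to an orbit of a maximal compact subgroup of $G$, so its homology is finite-dimensional. Theorem~\ref{main} applies.
\end{proof}

\begin{corollary}
A closed $4$-manifold which carries a Thurston geometry and a transitive Anosov diffeomorphism is finitely covered by the $4$-torus.
\end{corollary}

\begin{proof}
By \cite{Ne21}, such a manifold is finitely covered by a product of two aspherical surfaces. By Corollary~\ref{bundle}, neither surface is hyperbolic.
\end{proof}

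We close with two examples which mark the limits of Theorem~\ref{main}.

\begin{example}
There are hyperbolic automorphisms of nilmanifolds whose fundamental groups are not virtually abelian \cite{Sm67}. So `virtually nilpotent' cannot be replaced by `virtually abelian'.

A pseudo-Anosov homeomorphism of a closed hyperbolic surface is transitive and expansive, and the fundamental group of the surface is a lattice in ${\rm PSL}(2,\R)$ when the surface is orientable. So Theorem~\ref{main} fails for transitive expansive homeomorphisms. What such a map lacks is the bracket near its singular points, which is the property used in Lemma~\ref{puncture}.
\end{example}

\end{document}
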